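\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\bfind}[1]{{\bf #1}}
\newcommand{\sn}{\par\smallskip\noindent}
\newcommand{\pars}{\par\smallskip}
\newcommand{\chara}{\mbox{\rm char}\,}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\LL}{\mathbb L}

\begin{document}
\title[Uniformization of deeply ramified fields]{Uniformization of deeply
ramified fields and the reduction of mixed characteristic to positive
characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

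\begin{abstract}\noindent
One form of Zariski's local uniformization conjecture asserts that every
valuation ring is a filtered colimit of regular rings of finite type over
$\Z$. We prove this for all deeply ramified and roughly deeply ramified
fields, of arbitrary rank and characteristic, and in particular for all
perfectoid fields. For arbitrary valuation rings we prove that this form of
the conjecture holds in mixed characteristic $(0,p)$ if and only if it holds
in characteristic $p$. It suffices to prove it for rank 1 valuations on
function fields over $\F_p$ whose completion is a separable extension. The
proofs rest on two results about truncations of valuation rings. In rank 1,
uniformizability can be read off from any one quotient of characteristic $p$
that is not a field. Further, countable truncated valuation rings lift to
both characteristics, without any assumption of deep ramification.
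\end{abstract}

\maketitle

\section{Introduction}
This paper is about local uniformization in positive residue characteristic.
Kuhlmann and Rzepka \cite{KR} studied deeply ramified fields with this
problem in view. They showed that these fields have only independent defect,
which they expected to be the less harmful kind. They also found that their
behaviour in mixed characteristic closely follows that in positive
characteristic. We will confirm both points for uniformization. The parallel
between the characteristics will turn out to hold for all valued fields.

Throughout, $p$ is a prime. The maximal ideal of a valuation ring $V$ is
denoted by $\cM_V\,$, and its \bfind{prime ring} ($\Z$ or $\F_p$) by
$\Lambda_V\,$. We say that $V$ has \bfind{mixed characteristic} if it has
characteristic $0$ and $p\in\cM_V\,$. A \bfind{finitely generated ring} is
an algebra of finite type over $\Z$.

We call a ring $R$ \bfind{uniformizable} if every homomorphism from a
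finitely generated ring to $R$ factors through a regular finitely generated
ring. Equivalently, $R$ is a filtered colimit of regular finitely generated
rings. Local uniformization implies:
\sn
{\bf (U)} \ every valuation ring is uniformizable.
\sn
The classical problem asks in addition that the regular rings be birational
models. Statement (U) is the form that carries properties of regular rings
over to valuation rings by passing to limits (cf.\ \cite{AD}).

Let us recall what is known. Statement (U) holds in residue characteristic
$0$ by Zariski \cite{Za}, and for fields of Kronecker dimension at most $3$
by Cossart and Piltant \cite{CP}. Temkin's inseparable local uniformization
\cite{Te1} gives it for perfect fields of characteristic $p$. De Jong's
alterations \cite{dJ} give it for algebraically closed fields. For
uniformization after finite extensions of controlled type, see \cite{KK} and
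\cite{Te2}.

\pars
Take a valued field $(K,v)$ with valuation ring $V$ and $p\in\cM_V\,$.
Following \cite{KR}, it is a \bfind{roughly deeply ramified field}, or
\bfind{rdr field}, if $vp$ is not the smallest positive element of $vK$ and
the Frobenius is surjective on the valuation ring of the completion modulo
$p$. All valued fields of residue characteristic $0$ count as rdr fields.
Tame, semitame, deeply ramified and perfectoid fields are rdr fields.

\begin{theorem}                                        \label{rdr}
The valuation ring of every rdr field is uniformizable.
\end{theorem}

In mixed characteristic this is the counterpart of Temkin's theorem for
perfect fields. In characteristic $p$ it covers all fields that are dense in
their perfect hull, and these may be finitely generated. For large fields
the regular rings can be taken to be subrings:

\begin{corollary}                                      \label{union}
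Let $(K,v)$ be a henselian rdr field of mixed characteristic and of infinite
transcendence degree over $\Q$, for instance a perfectoid field of
characteristic $0$. Then its valuation ring is the directed union of its
regular finitely generated subrings.
\end{corollary}

Our second main result assumes no deep ramification.

\begin{theorem}                                        \label{equiv}
The following assertions are equivalent:
\sn
a) all valuation rings of characteristic $p$ are uniformizable,
\sn
b) all rank 1 valuation rings of characteristic $p$ are uniformizable,
\sn
c) all valuation rings of mixed characteristic $(0,p)$ are uniformizable,
\sn
d) all rank 1 valuation rings of mixed characteristic $(0,p)$ are
uniformizable,
\sn
e) the valuation ring of a rank 1 valued function field $F$ over $\F_p$ is
uniformizable whenever the completion of $F$ is separable over $F$.
\end{theorem}

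Thus local uniformization for varieties over the prime fields $\F_p$ implies
(U) in full, including the arithmetic case. Assertion e) complements
Theorem~\ref{rdr}. A deeply ramified field of characteristic $p$ has its
whole perfect hull inside its completion, and by e), inseparable extensions
inside the completion can always be disregarded.

\pars
Both theorems are derived from the following two results.

\begin{theorem}                                        \label{trunc}
Take a valuation ring $V$, an ideal $\fa$ with $p\in\fa$, and
$\varpi\in\cM_V\setminus\fa$. Assume that $V/\fa$ is a quotient of some
uniformizable valuation ring, of any characteristic. Let $A\to V$ be a
homomorphism from a finitely generated ring such that $A\to V[1/\varpi]$
factors through a smooth $\Lambda_V$-algebra. Then $A\to V$ factors through
a regular finitely generated ring.

In particular, if $V$ has rank 1, then $V$ is uniformizable.
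\end{theorem}

Here the value of $\varpi$ may be arbitrarily small, and it bears no
relation to the singularities of $A$.

\begin{theorem}                                        \label{lift}
Take a countable valuation ring $V$ and a nonzero $\varpi\in\cM_V$ with
$p\in\varpi^2V$. Let $R$ be a complete discrete valuation ring with residue
field $\F_p$ and uniformizer $\pi$ such that $p\in\pi^2R$. Then there is a
$\pi$-adically complete valuation ring $V'\supseteq R$ with an isomorphism
\[
V'/\pi^2V'\>\simeq\>V/\varpi^2V
\]
sending $\pi$ to $\varpi$. If $V$ has rank 1, then so has $V'$.
\end{theorem}

For $R=\F_p[[\pi]]$, the ring $V'$ is a substitute for the tilt when $V$ is
not deeply ramified.

\pars
The comparison of the two characteristics through truncations goes back to
Krasner and Deligne \cite{De} for local fields, and it underlies tilting
\cite{Sch}. Jahnke and Kartas \cite{JK} showed that truncations control the
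first order theories of perfectoid fields. The use of Newton's lemma in
Section~\ref{sectdiv} is in the manner of N\'eron--Popescu desingularization
\cite{Po}; a related criterion for ind-smoothness of flat homomorphisms is
due to Tang \cite{Ta}. Our situation differs in that $V$ is in general not
ind-smooth over any given base, and the two valuation rings being compared
need not share a base ring. For classical local uniformization, the
reduction to rank 1 is due to Novacoski and Spivakovsky \cite{NS}.
Theorem~\ref{lift} depends on the computation of cotangent complexes by
Gabber and Ramero \cite{GR}.

We do not prove (U) for arbitrary valuation rings. Nor do we obtain
birational models, since our constructions increase the dimension.

Theorem~\ref{trunc} will be proved in Section~\ref{secttrunc},
Theorem~\ref{lift} in Section~\ref{sectlift}, and the remaining results in
Section~\ref{sectmain}.

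\section{Preliminaries}
\subsection{Uniformizable rings}
\mbox{ }\sn
The \bfind{center} of a homomorphism $D\to V$ to a valuation ring is the
preimage of $\cM_V\,$. To \bfind{shrink} $D$ means to invert one element
outside of the center. The regular locus of a finitely generated ring is
open. Hence if $D$ is finitely generated and regular at the center, then it
becomes a regular domain after shrinking.

The image of a finitely generated ring in $V$ lies in $V\cap F$ for a
finitely generated field $F$. So $V$ is uniformizable if all of these rings
$V\cap F$ are. They are countable and of finite rank.

\begin{lemma}                                          \label{known}
1) If $V$ is a field, or a valuation ring containing $\Q$, or a
uniformizable valuation ring of characteristic $p$, then every homomorphism
from a finitely generated ring to $V$ factors through a smooth
$\Lambda_V$-algebra.
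\sn
2) Every perfect valuation ring of characteristic $p$ is uniformizable.
\sn
3) A localization at a prime ideal of an \'etale algebra over a
uniformizable valuation ring is a uniformizable valuation ring.
\end{lemma}
\begin{proof}
1): We may replace the finitely generated ring by its image. For fields, the
assertion is generic smoothness. For valuation rings containing $\Q$, it
follows from Zariski's theorem \cite{Za} by spreading out. In the last case,
we use that regular finitely generated $\F_p$-algebras are smooth.
\sn
2): Let $A$ be a finitely generated subring of a valuation ring of
characteristic $p$, and $F$ its quotient field. By
\cite[Theorem 1.3.2]{Te1}, there is a finite purely inseparable extension
$F'|F$ and a finitely generated ring containing $A$, with quotient field
$F'$, on which the valuation is centered at a smooth point. If the valuation
ring is perfect, then its quotient field contains $F'$.
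\sn
3): Such a localization is a valuation ring \cite[Tag 0ASJ]{St}. An \'etale
algebra over a filtered colimit descends to one of its terms, and \'etale
algebras over regular rings are regular.
\end{proof}

We will use the following fact several times.

\begin{lemma}                                          \label{param}
Let $P$ be a smooth $\Z$-algebra and $\fn$ a prime ideal containing $p$.
Then $P_\fn$ is regular and $p\notin\fn^2P_\fn\,$. If $p,g_1,\ldots,g_c$ is
part of a regular system of parameters of $P_\fn\,$, then
$dg_1,\ldots,dg_c$ are linearly independent in $\Omega_{P|\Z}\otimes k(\fn)$.
\end{lemma}
\begin{proof}
The first assertion holds since $p$ is a nonzerodivisor and $P_\fn/pP_\fn$
is regular. The second holds since $k(\fn)|\F_p$ is separable, so that the
cotangent space of $P_\fn/pP_\fn$ embeds in $\Omega_{P|\Z}\otimes k(\fn)$.
\end{proof}

\subsection{Tilts}
\begin{lemma}                                          \label{tilt}
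Let $V$ be a valuation ring of mixed characteristic such that the Frobenius
is surjective on $V/pV$. Then there is a perfect valuation ring $V^\flat$ of
characteristic $p$ with a surjection $V^\flat\to V/pV$. If $\varpi\in\cM_V$,
$p\in\varpi^2V$ and $t\in V^\flat$ is a preimage of $\varpi$, then
$V^\flat/t^2V^\flat\simeq V/\varpi^2V$.
\end{lemma}
\begin{proof}
Let $V^\flat$ be the inverse limit of $V/pV$ along the Frobenius. It is
perfect and maps onto $V/pV$. The $p$-adic completion $\hat V$ is a
valuation ring. As a multiplicative monoid, $V^\flat$ is the inverse limit
of $\hat V$ along $x\mapsto x^p$ \cite[Lemma 3.2]{BMS}. The first projection
$x\mapsto x^\sharp\in\hat V$ lifts the map to $V/pV$.

It follows that $V^\flat$ is a domain in which $x$ divides $y$ if and only
if $x^\sharp$ divides $y^\sharp$. Hence it is a valuation ring. The last
assertion holds since $t^\sharp$ generates $\varpi\hat V$.
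\end{proof}

\subsection{The cotangent complex}
\mbox{ }\sn
We write $\LL_{B|A}$ for the cotangent complex and use homological degrees.
Besides transitivity and flat base change, we need the following facts.
\sn
{\bf (C1)} If $B$ is a perfect $\F_p$-algebra, then $\LL_{B|\F_p}=0$
\cite[Lemma 6.5.13]{GR}.
\sn
{\bf (C2)} Let $V\subseteq W$ be the valuation rings of an extension of
valued fields. Then $H_i(\LL_{W|V})=0$ for $i>1$, and $H_1(\LL_{W|V})$ is
torsion free \cite[Theorem 6.5.8]{GR}. Over $W$, torsion free modules are
flat and all modules have flat dimension at most $1$. Hence for every
$W$-module $N$, the complex $\LL_{W|V}\otimes^L_WN$ has no homology in
degrees $>1$.
\sn
{\bf (C3)} Let $R$ and $\pi$ be as in Theorem~\ref{lift}, let $B$ be a flat
$R/\pi^n$-algebra, and set $B_1=B/\pi B$. The obstruction to lifting $B$ to
a flat $R/\pi^{n+1}$-algebra lies in $\Ext^2_{B_1}(\LL_{B_1|\F_p},B_1)$
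\cite[III.2.1.3.3]{Il}.

\section{Uniformization from truncations}              \label{secttrunc}
\subsection{Dividing families}                         \label{sectdiv}
\mbox{ }\sn
Take a valuation ring $V$ and a nonzero $\varpi\in\cM_V\,$. We consider
finitely generated $\Lambda_V$-algebras $D$, each given with a homomorphism
to $V$ and an element $\tau$ that is mapped to $\varpi$. A nonempty class
$\cD$ of such algebras will be called a \bfind{dividing family} for
$(V,\varpi)$ if the following conditions hold:
\sn
{\bf (D1)} every $D\in\cD$ is regular at the center;
\sn
{\bf (D2)} if $D\in\cD$, then $D[X]\in\cD$, for every choice of the image of
$X$ in $V$;
\sn
{\bf (D3)} if $D\in\cD$ and $f\in D$ is mapped into $\varpi V$, then there
is a homomorphism $D\to D'\in\cD$, compatible with $\tau$ and with the maps
to $V$, such that $f\in\tau D'$.

\pars
Condition (D3) can be iterated. Suppose that $f$ is mapped into $\varpi^nV$
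and that $f=\tau f_1$ in $D'$. Then $f_1$ is mapped into $\varpi^{n-1}V$.
Hence after $n$ steps we reach a member of $\cD$ in which $\tau^n$ divides
$f$. If $f$ is mapped to $0$, then this applies for every $n$.

\begin{proposition}                                    \label{newton}
Let $\cD$ be a dividing family for $(V,\varpi)$. Take a homomorphism
$A\to V$ from a finitely generated ring such that $A\to V[1/\varpi]$ factors
through a smooth $\Lambda_V$-algebra. Then $A\to V$ factors through a
regular finitely generated ring that is \'etale over a member of $\cD$.
\end{proposition}
\begin{proof}
Write $\Lambda=\Lambda_V\,$, and let $A\to C\to V[1/\varpi]$ be the given
factorization. Extend the second map to $C[T^{\pm1}]$ by $T\mapsto\varpi$.
Multiplying generators of $C$ by powers of $T$, we obtain elements $c_i$
which are mapped into $V$. Let $A'$ be the subring generated by $T$, the
$c_i$ and the image of $A$. It is mapped into $V$, and
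$A'[1/T]=C[T^{\pm1}]$. Replacing $A$ by $A'$, we may assume that
\[
A\>=\>\Lambda[X_1,\ldots,X_n]/I
\]
is smooth over $\Lambda$ at the center of $A\to V[1/\varpi]$. Let $a\in V^n$
be the image of $X$.

By the Jacobian criterion, after renumbering the variables there are
$f=(f_1,\ldots,f_c)$ in $I$ and $h\in\Lambda[X]$ with the following
properties. First, $hI\subseteq(f_1,\ldots,f_c)$. Second, if
$J=(\partial f_i/\partial X_j)_{i,j\le c}$ and $\Delta=\det J$, then
$h(a)\Delta(a)$ is a unit of $V[1/\varpi]$. In particular,
$\Delta(a)b=\varpi^e$ for some $b\in V$ and $e\ge0$.

By (D2), some $D\in\cD$ contains preimages $x$ of $a$ and $\tilde b$ of $b$.
The elements $\Delta(x)\tilde b-\tau^e$ and $f_i(x)$ are mapped to $0$. By
iterating (D3) we may therefore assume that
\[
\Delta(x)\tilde b-\tau^e\in\tau^{e+1}D\quad\mbox{ and }\quad
f_i(x)\in\tau^{2e}D\;\mbox{ for all }i\>.
\]
After shrinking $D$, the first relation shows that $\Delta(x)$ divides
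$\tau^e$. Hence
\[
f(x)\>=\>\Delta(x)^2\,\varepsilon\quad\mbox{ with }\;\varepsilon\in D^c\>.
\]
As $f(a)=0$ and $\Delta(a)\ne0$, the image of $\varepsilon$ in $V^c$ is $0$.

Take new variables $Y=(Y_1,\ldots,Y_c)$ and set $x'=x+\Delta(x)(Y,0)$. Let
$J^*$ be the adjugate of $J(x)$. The Taylor expansion gives
\[
f(x')\>=\>\Delta(x)^2\varepsilon+\Delta(x)J(x)Y+\Delta(x)^2q(Y)
\>=\>\Delta(x)J(x)\bigl(Y+J^*\varepsilon+J^*q(Y)\bigr),
\]
where the entries of $q(Y)$ lie in $(Y)^2$. Set
\[
E\>:=\>D[Y]\big/\bigl(Y+J^*\varepsilon+J^*q(Y)\bigr)\>.
\]
The map $D\to V$ extends to $E$ by $Y\mapsto0$, and this sends $x'$ to $a$.
At $Y=0$ the Jacobian matrix of the defining equations is the identity. So
after shrinking, $E$ is \'etale over $D$, and by (D1) we may assume that it
is a regular domain.

In $E$ we have $f(x')=0$. Also $h(x')\ne0$, because $h(a)\ne0$. Thus all of
$I$ vanishes at $x'$, and $X\mapsto x'$ gives the required factorization.
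\end{proof}

As a first application, we recover a case of N\'eron desingularization.

\begin{corollary}                                      \label{unram}
If $V$ has mixed characteristic and $\cM_V=pV$, then every homomorphism from
a finitely generated ring to $V$ factors through a smooth $\Z$-algebra.
\end{corollary}
\begin{proof}
We show that the smooth $\Z$-algebras with a map to $V$, and $\tau=p$, form
a dividing family for $(V,p)$. Only (D3) needs a proof. After shrinking, the
center of such an algebra $P$ is generated by a regular system of parameters
$p,g_1,\ldots,g_c\,$. The map to $V$ extends to
$P'=P[Z_1,\ldots,Z_c]/(g_j-pZ_j)_j\,$, which by Lemma~\ref{param} is smooth
over $\Z$ after shrinking. Every element of the center of $P$ lies in $pP'$.

Since $V[1/p]$ contains $\Q$, our assertion follows from part 1) of
Lemma~\ref{known} and Proposition~\ref{newton}.
\end{proof}

\subsection{Construction of dividing families}
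\mbox{ }\sn
Take a valuation ring $V$, an ideal $\fa$ with $p\in\fa$, and
$\varpi\in\cM_V\setminus\fa$. As the ideals of $V$ are linearly ordered,
\begin{equation}                                       \label{asmall}
\fa\>\subseteq\>\varpi\cM_V\>.
\end{equation}
We will work with a condition that is somewhat weaker than the assumption of
Theorem~\ref{trunc}:
\sn
{\bf (L)} every homomorphism from a smooth $\Z$-algebra $P$ to $V/\fa$
factors as $P\to V'\to V/\fa$, where $V'$ is a uniformizable valuation ring
and the second homomorphism is local.

\begin{proposition}                                    \label{family}
If {\rm (L)} holds, then there is a dividing family for $(V,\varpi)$.
\end{proposition}
\begin{proof}
By a \bfind{chart} we mean a smooth $\Z$-algebra $P$ with a homomorphism
$\alpha:P\to V$ and elements $\tau,u$ such that $\alpha(\tau)=\varpi$ and
$\alpha(u)=p/\varpi$. If $\chara V=p$, then we require that $u=0$. Let $\cD$
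consist of the $\Lambda_V$-algebras
\[
D\>=\>P/(p-\tau u)
\]
for all charts $P$. By (\ref{asmall}), both $\tau$ and $u$ lie in the
center. Hence by Lemma~\ref{param}, $p-\tau u$ is a regular parameter there.
This proves (D1), and (D2) is clear.

\pars
To prove (D3), take a chart $P$ and $f\in P$ with $\alpha(f)\in\varpi V$.
Since $p\in\tau D$, it suffices to find a homomorphism of charts $P\to P'$
such that $f\in(p,\tau)P'$.

By (L), the reduction of $\alpha$ modulo $\fa$ is the composition of some
$\beta:P\to V'$ and a local homomorphism $\rho:V'\to V/\fa$. Set
$t=\beta(\tau)\in\cM_{V'}\,$. We claim that
\begin{equation}                                       \label{divV'}
\beta(f)\in tV'\quad\mbox{ and }\quad p\in t\cM_{V'}\>.
\end{equation}
If the first assertion were false, then $t\in\beta(f)\cM_{V'}\,$. Applying
$\rho$ and (\ref{asmall}), we would obtain $\varpi\in\varpi\cM_V\,$, which is
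absurd. If the second were false, then $t\in pV'$, and so $\varpi\in\fa$,
contrary to our assumption.

By (\ref{divV'}), $\beta$ extends to
\[
A_0\>:=\>P[G,U]/(f-\tau G,\;p-\tau U)
\]
in such a way that $U$ is mapped into $\cM_{V'}\,$. As $V'$ is
uniformizable, $A_0\to V'$ factors through a regular finitely generated ring
$B$. Extend $P[G,U]\to B$ to a surjection
\[
Q\>:=\>P[G,U,Y_1,\ldots,Y_m]\>\longrightarrow\>B\>,
\]
and let $I$ be its kernel. Extend $\alpha$ to $Q$ by sending each variable
to some lift of its image under $Q\to B\to V'\to V/\fa$. Then
$\alpha(I)\subseteq\fa$. Since $\rho$ is local, the maps $Q\to V$ and
$Q\to V'$ have the same center $\fn$.

Both $Q_\fn$ and $Q_\fn/IQ_\fn$ are regular, so $IQ_\fn$ is generated by
part of a regular system of parameters. The element $p-\tau U$ lies in $I$
and is congruent to $p$ modulo $\fn^2$. By Lemma~\ref{param} it can be taken
as one of these generators. Thus
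\[
IQ_\fn\>=\>(p-\tau U,\,g_1,\ldots,g_c)\,Q_\fn\>,
\]
where $g_j\in I$ and $p,g_1,\ldots,g_c$ is part of a regular system of
parameters.

By (\ref{asmall}), $\alpha(g_j)=\varpi s_j$ with $s_j\in\cM_V\,$. So
$\alpha$ extends to
\[
P'\>:=\>Q[Z_1,\ldots,Z_c]/(g_j-\tau Z_j)_{1\le j\le c}
\]
by $Z_j\mapsto s_j\,$. Both $\tau$ and $Z_j$ vanish at the center. Therefore
the differential of $g_j-\tau Z_j$ at the center is $dg_j\,$, and these
differentials are linearly independent by Lemma~\ref{param}. Hence after
shrinking, $P'$ is smooth over $\Z$, that is, a chart.

After shrinking once more,
\[
IP'\>=\>(p-\tau U,\,\tau Z_1,\ldots,\tau Z_c)\,P'\>\subseteq\>(p,\tau)P'\>.
\]
Since $f-\tau G\in I$, we conclude that $f\in(p,\tau)P'$.
\end{proof}

Note that $\beta$ is chosen anew at each application of (D3). This is why
one fixed truncation yields divisibility by all powers of $\tau$.

\subsection{Proof of Theorem~\ref{trunc}}
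\mbox{ }\sn
Write $V/\fa=V_0/J$ with $V_0$ a uniformizable valuation ring. We verify
(L). Take a homomorphism $P\to V_0/J$ with $P$ smooth over $\Z$. By the
lifting property of smooth algebras \cite[Tag 07M7]{St}, it lifts to an
\'etale $V_0$-algebra $C$ with $C/JC=V_0/J$. Let $V'$ be the localization of
$C$ at the preimage of the maximal ideal of $V/\fa$. By part 3) of
Lemma~\ref{known}, it is a uniformizable valuation ring. So (L) holds, and
the first assertion follows from Propositions~\ref{family}
and~\ref{newton}.

If $V$ has rank 1, then $V[1/\varpi]$ is a field. By part 1) of
Lemma~\ref{known}, the first assertion then applies to every $A\to V$.
\qed

\section{Lifting of truncated valuation rings}         \label{sectlift}
In this section, $V$ is a valuation ring and $\varpi\in\cM_V$ is a nonzero
element with $p\in\varpi^2V$. We set $V_1=V/\varpi V$ and
$V_2=V/\varpi^2V$.

\subsection{The cotangent complex of a truncation}
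\mbox{ }\sn
The map $V_2\to V_1$ is a square zero extension of $\F_p$-algebras. Its
kernel is a free $V_1$-module with basis $\varpi$. Hence it is classified by
a morphism
\[
\kappa_V:\;\LL_{V_1|\F_p}\>\longrightarrow\>V_1[1]\>.
\]
We complete it to a distinguished triangle
\begin{equation}                                       \label{triangle}
\Phi\>\longrightarrow\>\LL_{V_1|\F_p}\>\longrightarrow\>V_1[1]\>.
\end{equation}
The next proposition says that the cotangent complex of $V_1$ looks like
that of a hypersurface in a smooth variety.

\begin{proposition}                                    \label{flat}
The complex $\Phi$ is a flat $V_1$-module, placed in degree $0$.
\end{proposition}
\begin{proof}
Extend the valuation to an algebraic closure of the quotient field of $V$.
Let $W$ be its valuation ring, and define $W_1\,$, $W_2$ and $\kappa_W$ as
above. There is a perfect valuation ring $W^\flat$ with
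$W^\flat/t^2W^\flat\simeq W_2\,$, where $t$ corresponds to $\varpi$. In
characteristic $p$ we take $W$ itself, and in mixed characteristic we use
Lemma~\ref{tilt}. By (C1),
\[
\LL_{W_1|\F_p}\>\simeq\>\LL_{W_1|W^\flat}\>\simeq\>
(tW^\flat/t^2W^\flat)[1]\>.
\]
This isomorphism classifies the extension $W_2\to W_1\,$. Hence $\kappa_W$
is an isomorphism.

The morphisms $\kappa_V$ and $\kappa_W$ are compatible with $V\to W$.
Consequently, $\Phi\otimes^L_{V_1}W_1$ is the fibre of
$\LL_{V_1|\F_p}\otimes^L_{V_1}W_1\to\LL_{W_1|\F_p}\,$. Transitivity and flat
base change give
\[
\Phi\otimes^L_{V_1}W_1\>\simeq\>\LL_{W_1|V_1}[-1]\>\simeq\>
(\LL_{W|V}\otimes^L_WW_1)[-1]\>.
\]

Take any $V_1$-module $N$. By (C2), the complex
$(\Phi\otimes^L_{V_1}N)\otimes_{V_1}W_1$ has no homology in positive
degrees. As $W_1$ is faithfully flat over $V_1\,$, the same holds for
$\Phi\otimes^L_{V_1}N$. On the other hand, (\ref{triangle}) shows that
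$\Phi$ has no homology in negative degrees. Together, these two statements
prove our assertion.
\end{proof}

\begin{corollary}                                      \label{ext}
If $V$ is countable, then $\Ext^2_{V_1}(\LL_{V_1|\F_p},V_1)=0$.
\end{corollary}
\begin{proof}
In this case, $\Phi$ is a countable flat module over a countable ring. It
therefore has projective dimension at most $1$ \cite{Je}, and
$\Ext^2(\Phi,V_1)=0$. Also $\Ext^2(V_1[1],V_1)=\Ext^1(V_1,V_1)=0$. Now apply
(\ref{triangle}).
\end{proof}

\subsection{Proof of Theorem~\ref{lift}}
\mbox{ }\sn
We have $R/\pi^2=\F_p[\pi]/(\pi^2)$. We make $V_2$ an algebra over this ring
by $\pi\mapsto\varpi$. It is flat, because the annihilator of $\varpi$ in
$V_2$ is $\varpi V_2\,$. By (C3) and Corollary~\ref{ext}, we find
successively flat $R/\pi^n$-algebras $V_n$ with $V_{n+1}/\pi^n=V_n\,$. Their
inverse limit $V'$ is $\pi$-adically complete and has no $\pi$-torsion, and
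$V'/\pi^2V'=V_2\,$.

We show that $V'$ is a valuation ring. Take $b\in V'\setminus\pi V'$. Its
image in $V_2$ divides $\varpi$, so $\pi=bc+\pi^2d$ for some $c,d\in V'$. As
$1-\pi d$ is a unit, $b$ divides $\pi$. In particular, $b$ is a
nonzerodivisor. Every nonzero element has the form $\pi^nb$ with such a $b$,
so $V'$ is a domain.

Now take two nonzero elements $\pi^nb$ and $\pi^mb'$ of this form. If $n<m$,
then the first divides the second. If $n=m$, then we may assume that $b$
divides $b'$ modulo $\pi^2$. Since $b$ divides $\pi$, it then divides $b'$.
So $V'$ is a valuation ring.

Finally, assume that $V$ has rank 1. Then every nonunit of $V_1$ is
nilpotent, so every element of $\cM_{V'}$ has a power in $\pi V'$. As every
nonzero element of $V'$ divides a power of $\pi$, also $V'$ has rank 1.
\qed

\section{Deeply ramified fields and arbitrary valued fields}
\label{sectmain}
\subsection{Proof of Theorem~\ref{rdr}}
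\mbox{ }\sn
Let $V$ be the valuation ring of an rdr field $(K,v)$, and take a
homomorphism $A\to V$ from a finitely generated ring. By part 1) of
Lemma~\ref{known}, we may assume that $v$ is nontrivial and that the residue
characteristic is $p>0$.

\pars
Assume first that $\chara K=p$. The map $A\to K$ factors through a smooth
$\F_p$-algebra. The image of this algebra lies in $V[1/\varpi]$ for some
nonzero $\varpi\in\cM_V\,$. By \cite[Theorem 1.2]{KR}, $(K,v)$ is dense in
its perfect hull. Hence $V/\varpi^2V=V'/\varpi^2V'$, where $V'$ is the
valuation ring of the perfect hull. By part 2) of Lemma~\ref{known}, $V'$ is
uniformizable. Now Theorem~\ref{trunc} applies with $\fa=\varpi^2V$.

\pars
Now assume that $\chara K=0$. By \cite[Lemmas 4.1 and 4.3]{KR}, the
Frobenius is surjective on $V/pV$ and there is $\varpi\in K$ with
$v\varpi=\frac1p\,vp$. By Lemma~\ref{tilt} and part 2) of Lemma~\ref{known},
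$V/pV$ is a quotient of a uniformizable valuation ring. The ring
$V[1/\varpi]=V[1/p]$ contains $\Q$, so $A\to V[1/\varpi]$ factors through a
smooth $\Z$-algebra. Now Theorem~\ref{trunc} applies with $\fa=pV$.
\qed

\subsection{Proof of Corollary~\ref{union}}
\mbox{ }\sn
Take a finitely generated subring $A$ of the valuation ring $V$, with
quotient field $F$. By Theorem~\ref{rdr}, the inclusion factors as
$A\to B\to V$ with $B$ a regular finitely generated domain. We will replace
$B\to V$ by an injective homomorphism over $A$.

The $F$-algebra $B\otimes_AF$ is a regular domain, hence smooth since
$\chara F=0$. Choose \'etale coordinates $z_1,\ldots,z_m$ at its given
$K$-point. We apply the implicit function theorem for henselian fields.
Every tuple in a small enough ball around the coordinates of this point
comes from a nearby $K$-point, which still sends the generators of $B$ into
$V$.

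As $K|F$ has infinite transcendence degree, the ball contains a tuple that
is algebraically independent over $F$. The corresponding point is generic.
It therefore gives an injective homomorphism $B\to V$ over $A$.
\qed

\subsection{Proof of Theorem~\ref{equiv}}
\mbox{ }\sn
The implications c)$\Rightarrow$d) and b)$\Rightarrow$e) are trivial. In
each of the other implications we have to show that a given valuation ring
$V$ is uniformizable. We may assume that its quotient field $K$ is finitely
generated, so that $V$ is countable and of finite rank. We may also assume
that $V\ne K$.

\sn
b)$\Rightarrow$a): We use induction on the rank. Let $\fq$ be the largest
prime ideal of $V$ other than $\cM_V\,$, and take
$\varpi\in\cM_V\setminus\fq$. The ring $V/\fq$ is uniformizable by b), and
$V[1/\varpi]=V_\fq$ is uniformizable by induction. In view of part 1) of
Lemma~\ref{known}, Theorem~\ref{trunc} with $\fa=\fq$ applies to every
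$A\to V$.

\sn
a)$\Rightarrow$c): Let $\fq$ be the radical of $pV$, which is a prime ideal.
We distinguish two cases.

Assume first that there is $\varpi\in\fq$ with $p\in\varpi^2V$. By
Theorem~\ref{lift} with $R=\F_p[[\pi]]$, the ring $V/\varpi^2V$ is a
quotient of a valuation ring of characteristic $p$. That ring is
uniformizable by a). Since $V[1/\varpi]=V[1/p]$ contains $\Q$,
Theorem~\ref{trunc} with $\fa=\varpi^2V$ applies to every $A\to V$.

Now assume that there is no such $\varpi$. Then $p$ generates the maximal
ideal $\fq$ of $V_\fq\,$. For otherwise $p=xy$ with $x,y\in\fq$, and $x^2$
or $y^2$ would divide $p$ in $V$. Take any homomorphism $A\to V$ from a
finitely generated ring. By Corollary~\ref{unram}, $A\to V_\fq$ factors
through a smooth $\Z$-algebra. If $\fq=\cM_V\,$, then we are done.
Otherwise, the image of this algebra lies in $V[1/\varpi]$ for some
$\varpi\in\cM_V\setminus\fq$. As $V/\fq$ is uniformizable by a),
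Theorem~\ref{trunc} applies with $\fa=\fq$.

\sn
d)$\Rightarrow$b): Take a nonzero $\varpi\in\cM_V\,$. By Theorem~\ref{lift}
with $R=\Z_p[\sqrt p]$, the ring $V/\varpi^2V$ is a quotient of a rank 1
valuation ring of mixed characteristic. That ring is uniformizable by d). By
Theorem~\ref{trunc}, so is $V$.

\sn
e)$\Rightarrow$b): We view $vK$ as a countable subgroup of $\R$. Suppose
that it is discrete. Then by Cohen's theorem, $V/\cM_V^2$ is a quotient of
$k[t]_{(t)}\,$, where $k$ is the residue field. This ring is uniformizable
since $k$ is a union of smooth $\F_p$-algebras, and Theorem~\ref{trunc}
applies.

So we assume that $vK$ is dense in $\R$, and we fix a nonzero
$\varpi\in\cM_V\,$. Passing to the henselization does not change
$V/\varpi^2V$. By Theorem~\ref{trunc}, we may therefore replace $K$ by its
henselization.

\pars
Choose positive reals $\gamma_1,\gamma_2,\ldots$ that are rationally
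independent over $vK$. Extend $v$ to $K(T_1,T_2,\ldots)$ by
$vT_i=\gamma_i\,$. Let $K_n$ be the henselization of $K(T_1,\ldots,T_n)$,
and let $V_\infty$ be the valuation ring of $\bigcup_nK_n\,$. It is
henselian and of rank 1. We show that (L) holds for $V_\infty$ and
$\fa=\varpi^2V_\infty\,$.

Take a homomorphism $P\to V_\infty/\fa$ with $P$ smooth over $\Z$. After
shrinking, $S=P/pP$ is a domain and \'etale over some
$\F_p[x_1,\ldots,x_m]$. Choose $n$ such that the images of the $x_i$ have
lifts $a_i\in K_n\,$. By Hensel's Lemma, $S\to V_\infty/\fa$ lifts to a
homomorphism $S\to V_\infty$ with
\[
x_i\>\longmapsto\>a_i+\varpi^2T_{n+i}\>.
\]
These images are algebraically independent. So the lift embeds the quotient
field $F$ of $S$ in some $K_N$ with $N\ge n+m$.

The derivations $\varpi^{-2}\partial/\partial T_{n+i}$ of
$K_n(T_{n+1},\ldots,T_N)$ over $K_n$ are continuous. Hence they extend
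continuously to its completion, which contains $K_N\,$. Since
$F|\F_p(x_1,\ldots,x_m)$ is separable-algebraic, they restrict to the
derivations $\partial/\partial x_i$ of $F$. Thus the latter are continuous
and extend to the completion $\hat F$. It follows that the $p$-basis
$x_1,\ldots,x_m$ of $F$ remains $p$-independent in $\hat F$, that is,
$\hat F|F$ is separable.

The ring $V':=V_\infty\cap F$ is a field or has rank 1, so by e) it is
uniformizable. The homomorphism $V'\to V_\infty/\fa$ is local. This proves
(L). By Propositions~\ref{family} and~\ref{newton}, $V_\infty$ is
uniformizable.

\pars
It remains to return to $V$. Given $A\to V$, we now have a factorization
$A\to B\to V_\infty\cap K_n$ for some $n$, with $B$ regular and finitely
generated. As $vK$ is dense in $\R$, for each $i\le n$ there is a sequence
in $K$ whose values converge to $\gamma_i\,$. Let $T_i^*$ be its class in a
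nonprincipal ultrapower $K^*$ of $K$.

For $\gamma\in vK$ and integers $m_i\,$, the elements
$\gamma+\sum m_i\,vT_i^*$ and $\gamma+\sum m_i\gamma_i$ have the same sign.
Hence $T_i\mapsto T_i^*$ defines a valuation preserving embedding of
$K(T_1,\ldots,T_n)$ in $K^*$ over $K$. Since $K^*$ is henselian, it extends
to $K_n\,$.

So $B$ admits a homomorphism over $A$ to the valuation ring of $K^*$. Such a
homomorphism is a solution of finitely many polynomial equations with
coefficients in $V$. By \L o\'s' Theorem, there is also a homomorphism
$B\to V$ over $A$.
\qed

\end{document}
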